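\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\hS}{\hat\Sigma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Open books and integrality]{Open books and integrality\\ of quantum 3--manifold invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Beliakova and L\^e that the
Witten--Reshetikhin--Turaev (WRT) $SO(3)$ invariant of a closed
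3--manifold is an algebraic integer at each root of unity of odd order.
An open book expresses the invariant through traces of its monodromy, and
these traces are integral because the monodromy normalizes a ring of link
operators. As an application, we obtain integrality for all modular
categories with integral link invariants, including those coming from
quantum groups of higher rank.
\end{abstract}

\maketitle

\section*{Introduction}

The WRT invariants of 3--manifolds were predicted by Witten \cite{Wi} and
constructed by Reshetikhin and Turaev (see \cite{Tur}). Their $SO(3)$
version $\tau_M(\xi)$, due to Kirby and Melvin \cite{KM}, is defined for a
root of unity $\xi$ of odd order. It is a quotient of two elements of
$\Z[\xi]$, whose denominator grows with the size of a surgery link for $M$.
That this denominator cancels was discovered in stages. For $\xi$ of prime
order it was shown by H.~Murakami \cite{Mu} and by Masbaum and Roberts
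\cite{MR}. Habiro \cite{Hab} treated integral homology spheres at all
orders, and L\^e \cite{Le3} treated orders co--prime with the torsion of
$H_1(M,\Z)$. The general case is the main result of Beliakova and L\^e
\cite{BL}.

\begin{theorem}\label{main}
If $M$ is a closed oriented 3--manifold and $\xi$ is a root of unity of odd
order, then $\tau_M(\xi)\in\Z[\xi]$.
\end{theorem}

The proof in \cite{BL} has three parts: Habiro's divisibility theorem for
the cyclotomic expansion of the colored Jones polynomial, a divisibility
theorem for $q$--binomial sums derived from Andrews' identity, and a
reduction to diagonal linking matrices through the structure theory of
linking pairings. A second proof, by Beliakova, Chen and L\^e \cite{BCL},
also covers $SU(2)$ and manifolds containing links, and has the same three
parts.

The proof in this paper uses none of them. We present $M$ as an open book
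with connected binding and monodromy $f$. Up to harmless factors,
\[
\tau_M(\xi)=\sum_c\,[c]\,\tr\rho_c(f),
\]
where $\rho_c$ is the quantum representation of the mapping class group of
the page, with boundary color $c$. No denominator is visible in this formula.
Next, $f$ permutes the links in the thickened page, so conjugation by
$\rho_c(f)$ preserves the ring of link operators. This forces the ratios of
the eigenvalues of $\rho_c(f)$, on each irreducible piece, to be algebraic
integers. The product of these eigenvalues is a root of unity, and hence
they are algebraic integers themselves.

We rely on two classical results: the existence of open books, and the
existence of the Reshetikhin--Turaev topological quantum field theory
(TQFT) over $\C$. The only arithmetic we need is that the colored Jones
polynomial has integer coefficients, and that the twists and the framing
anomaly are roots of unity.

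The closest earlier idea is in March\'e's notes \cite{Ma}. He shows, at prime
level, that the quantum representation stabilizes a lattice, because the
mapping class group preserves an order in the reduced skein algebra.
Gilmer \cite{Gi} and Gilmer--Masbaum \cite{GM} argue in the direction
opposite to ours, from integrality of the invariants at prime level to
integrality properties of the representations. The trace and surgery formulas
go back to \cite{Wi}, and were applied to fibered links by Detcherry and
Kalfagianni \cite{DK}. The expression of Dehn twists through link operators
is found in \cite{Ro}, and the use of the trace form in Lemma \ref{algebra} is
an old device of Burnside (compare \cite{Ba}). To our knowledge, the
combination of these ideas into a proof of integrality is new.

Since nothing specific to $sl_2$ is involved, we also obtain the following.

\begin{theorem}\label{general}
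Let $\cC$ be a modular category over $\C$. Suppose that the invariants of all
links in $S^3$ colored by simple objects of $\cC$ lie in the ring of integers
of one number field. Then the WRT invariant of any closed oriented
3--manifold with a colored link inside, normalized to be $1$ on $S^3$, is an
algebraic integer.
\end{theorem}

\section{Quantum invariants}\label{defs}

This section recalls standard material. Manifolds are oriented, 3--manifolds
are connected, and links are framed and oriented. We fix a root of unity
$\xi$ of odd order $r$. For $r=1$ the invariant is identically $1$, so we
assume $r\ge3$.

\subsection{The colored Jones polynomial}
Let $J_L(n_1,\dots,n_m)$ be the Jones polynomial of a link $L\subset S^3$
whose $i$--th component carries the $n_i$--dimensional irreducible
$sl_2$--module. Its value on the $0$--framed unknot is
$[n]=(q^{n/2}-q^{-n/2})/(q^{1/2}-q^{-1/2})$. If all $n_i$ are odd, it lies
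in $\Z[q^{\pm1}]$ (see \cite{Le1}), and we evaluate it at $q=\xi$.

A \emph{color} is an element of $I=\{1,3,\dots,r-2\}$. Thus every colored
link $L\subset S^3$ has an invariant
\[
\langle L\rangle\in\Z[\xi].
\]
We write $d_n$ for the value of $[n]$. Adding a positive twist to the framing
of a component of color $n$ multiplies $\langle L\rangle$ by
$\theta_n=\xi^{(n^2-1)/4}$. Note that $\theta_n^r=1$.

These are the link invariants of the odd--dimensional part of the semisimple
ribbon category of $U_q(sl_2)$ at $q=\xi$. This category is modular for every
odd $r$. Indeed, $I$ represents the nonzero residues modulo $r$ up to sign,
so the Hopf link matrix $([ij])_{i,j\in I}$ is a nonzero multiple of the
Fourier transform on odd functions on $\Z/r$, and is invertible.

\subsection{Invariants of closed 3--manifolds}
Put $\Delta_\pm=\sum_{n\in I}d_n^2\theta_n^{\pm1}$. As in any modular
category, $\Delta_+\Delta_-=\sum_n d_n^2\ne0$, and $\Delta_+/\Delta_-$ is a
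root of unity \cite[Section 3.1]{BK}. Choose $\cD$ with
$\cD^2=\Delta_+\Delta_-$, and let $\kappa=\Delta_+/\cD$, which is again a root
of unity. The ring of integers $\cO$ of $\Q(\xi,\cD)$ contains $\cD$,
$\kappa^{\pm1}$ and all $\langle L\rangle$. For numbers or operators, we write
$x\doteq y$ if $x=\kappa^jy$ for some $j\in\Z$.

For a link $S$, let $S_\omega$ be the formal sum of all its colorings
$(n_1,\dots,n_m)$, taken with coefficients $d_{n_1}\cdots d_{n_m}$. Suppose $M$
is the result of surgery on an $m$--component link $S\subset S^3$, whose
linking matrix has $\sigma_+$ positive and $\sigma_-$ negative eigenvalues.
Any colored link $L\subset M$ can be isotoped into $S^3\setminus S$, and
\begin{equation}\label{Z}
Z(M,L)=\kappa^{\sigma_--\sigma_+}\,\cD^{-m-1}\,\langle S_\omega\cup L\rangle
\end{equation}
is an invariant of the pair $(M,L)$ \cite[Chapter II]{Tur}. It is immediate
from \eqref{Z} that if $M'$ is obtained from $M$ by surgery on a
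$k$--component link $S'$ disjoint from $L$, then
\begin{equation}\label{surgery}
Z(M',L)\doteq\cD^{-k}\,Z(M,S'_\omega\cup L).
\end{equation}

In the normalization of \cite{BL},
\[
\tau_M(\xi)=\frac{F_S}{(F_{U^+})^{\sigma_+}(F_{U^-})^{\sigma_-}},\qquad
F_S=\sum_{n_1,\dots,n_m}J_S(n_1,\dots,n_m)\prod_i[n_i]\,\Big|_{q=\xi}.
\]
Here $U^\pm$ is the $\pm1$--framed unknot, and the $n_i$ are odd with
$0<n_i<2r$. In particular $\tau_M(\xi)\in\Q(\xi)$. The summand vanishes for
$n_i=r$, and is unchanged under $n_i\mapsto2r-n_i$ by the first symmetry
principle (see \cite{KM,Le1}). Hence $F_S=2^m\langle S_\omega\rangle$ and
$F_{U^\pm}=2\kappa^{\pm1}\cD$, which gives
\begin{equation}\label{compare}
\tau_M(\xi)=(2\cD)^{m-\sigma_+-\sigma_-}\cdot\cD\,Z(M,\emptyset).
\end{equation}
The exponent is the first Betti number of $M$, so the first factor is in
$\cO$.

\subsection{The TQFT}\label{tqft}
Fix a closed connected surface $\hS$, a point $p\in\hS$ with a tangent
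direction, and a color $c$. By a \emph{cobordism} we mean a compact
3--manifold $W$ whose boundary is identified with $-\hS\sqcup\hS$, together
with a framed arc of color $c$ joining the two copies of $p$.

The Reshetikhin--Turaev TQFT provides a finite--dimensional complex vector
space $V_c$, and an operator $Z_c(W,L)\in\End V_c$ for every cobordism $W$
and colored link $L\subset W$ missing the arc. This operator is invariant under
diffeomorphisms relative to the boundary, and has the following properties.

\begin{enumerate}
\item[(Z1)] Up to $\doteq$, stacking of cobordisms corresponds to composition
of operators, and the product cobordism with the empty link gives the
identity.
\item[(Z2)] Let $\overline W$ be obtained by gluing the two ends of $W$
together, and let $K_c\subset\overline W$ be the colored knot formed by the
arc. Then $\tr Z_c(W,L)\doteq Z(\overline W,K_c\cup L)$.
\item[(Z3)] The surgery formula \eqref{surgery} holds for $Z_c$. Adding a
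positive twist to a component of color $n$ multiplies $Z_c$ by $\theta_n$.
\end{enumerate}

For the construction in an arbitrary modular category see
\cite[Chapters III and IV]{Tur}; for the $SO(3)$ case at all odd $r$ see also
\cite{BHMV}. The powers of $\kappa$ are the framing anomaly. Property (Z2) is
the usual trace formula. Property (Z3) is inherited from the closed case,
since the matrix entries of $Z_c(W,L)$ are fixed multiples of the invariants
of $W$ capped off by two handlebodies containing ribbon graphs.

\section{Integrality for all odd orders}\label{integrality}

Let $\Sigma$ be a compact connected surface with one boundary circle. Let
$\hS$ be $\Sigma$ capped off by a disk with center $p$. Elements of the
mapping class group $\Mod(\Sigma)$ fix $\partial\Sigma$ pointwise, and we
extend them to $\hS$ by the identity.

\subsection{Quantum invariants of open books}
For $f\in\Mod(\Sigma)$, let $C_f$ be the cobordism $\hS\times[0,1]$ with its
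top identified with $\hS$ by $f$. Its arc is $p\times[0,1]$, with the constant
framing. For a colored link $L\subset\Sigma\times(0,1)$ put
\[
\rho_c(f)=Z_c(C_f,\emptyset),\qquad \Phi_c(L)=Z_c(C_{\id},L).
\]
Let $LL'$ denote $L$ stacked above $L'$. By (Z1) we have
$\rho_c(\id)=\Phi_c(\emptyset)\doteq\id$ and
\begin{equation}\label{rules}
\begin{gathered}
\rho_c(f)\rho_c(g)\doteq\rho_c(fg),\qquad
\Phi_c(L)\Phi_c(L')\doteq\Phi_c(LL'),\\
\rho_c(f)\Phi_c(L)\doteq Z_c(C_f,L)\doteq\Phi_c(f(L))\rho_c(f).
\end{gathered}
\end{equation}
The theorem reduces to the next statement.

\begin{proposition}\label{key}
For all $c$, $f$ and $L$, the trace of $\rho_c(f)\Phi_c(L)$ is an algebraic
integer.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
We show more generally that $\cD Z(M,L)$ is an algebraic integer for every
colored link $L\subset M$. By \eqref{compare} this suffices, because
$\Z[\xi]$ is the ring of integers of $\Q(\xi)$.

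Every closed oriented 3--manifold has an open book decomposition with
connected binding (Alexander, Gonz\'alez-Acu\~na, Myers; see \cite{My}). This
means that, for some $\Sigma$ and $f$ as above, $M$ is the union of the
mapping torus of $f\colon\Sigma\to\Sigma$ and a solid torus whose meridians
are the circles $x\times S^1$, $x\in\partial\Sigma$. Equivalently, $M$ is
obtained from the closed mapping torus $N_f=\overline{C_f}$ by surgery on the
single framed knot $K=p\times S^1$. A page, together with the binding, is a
surface with nonempty boundary and so retracts onto a graph. By general
position we can isotope $L$ off it, and thus assume
$L\subset\Sigma\times(0,1)$.

Now \eqref{surgery} gives
\[
\cD\,Z(M,L)\doteq\sum_{c\in I}d_c\,Z(N_f,K_c\cup L),
\]
while (Z2) and \eqref{rules} give
\[
Z(N_f,K_c\cup L)\doteq\tr\big(\rho_c(f)\Phi_c(L)\big).
\]
Every term of the sum is an algebraic integer by Proposition \ref{key}.
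\end{proof}

\subsection{Technical results}
It remains to prove Proposition \ref{key}. We need one lemma from linear
algebra and one from topology.

\begin{lemma}\label{algebra}
Let $V$ be a finite--dimensional complex vector space. Let
$\Lambda\subset\End V$ be a subring with $1$ such that the abelian group
$\tr(\Lambda)$ is finitely generated, and let $A$ be the complex span of
$\Lambda$. Suppose that $t$ is a product of elements of $A$ of finite order,
and that $t\Lambda t^{-1}=\Lambda$. Then $\tr(tx)$ is an algebraic integer for
every $x\in\Lambda$.
\end{lemma}

\begin{proof}
The trace on $V$ is the sum of the traces on the composition factors of the
$A$--module $V$, so we may consider one such factor $E$. By Burnside's theorem
the action $\pi\colon A\to\End E$ is onto. Put $\Gamma=\pi(\Lambda)$ and
$u=\pi(t)$.

We first check that $\Gamma$ is a finitely generated abelian group. Choose a
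basis $x_1,\dots,x_s\in\Lambda$ of $A$, and define $\psi\colon A\to\C^s$ by
$\psi(y)=(\tr_V(x_iy))_i$. The kernel of $\psi$ is a two--sided ideal. Its
elements are nilpotent, since all their positive powers have trace zero. Its
image in the simple algebra $\End E$ is therefore zero. Hence $\Gamma$ is a
quotient of $\psi(\Lambda)\subset\tr(\Lambda)^s$, and is finitely generated.

Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $u$, with multiplicity.
Conjugation by $u$ preserves $\Gamma$, so on $\Gamma$ it is annihilated by a
monic polynomial with integer coefficients. Since $\Gamma$ spans $\End E$, the
same polynomial annihilates conjugation by $u$ on $\End E$. The eigenvalues of
this conjugation are the ratios $\lambda_i/\lambda_j$, which are thus algebraic
integers. Moreover $\det u$ is a root of unity, because $u$ is a product of
elements of finite order. The identity
\[
\lambda_i^{\,n}=\det u\cdot\prod_{j=1}^n\frac{\lambda_i}{\lambda_j}
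\]
now shows that each $\lambda_i$ is an algebraic integer. This settles the case
$x=1$, which is all that Theorem \ref{main} requires.

For general $x$, note that $u$ is a root of a monic integer polynomial. So
$R=\sum_{j\ge0}u^j\Gamma$ is a finitely generated abelian group, and it is a
ring because $\Gamma u=u\Gamma$. Every element of $R$, in particular
$\pi(tx)$, is then a root of a monic integer polynomial, and its trace is an
algebraic integer.
\end{proof}

From now on $c$ is fixed, and $\Lambda\subset\End V_c$ is the $\cO$--span of
the operators $\Phi_c(L)$ for all colored links $L\subset\Sigma\times(0,1)$.
By \eqref{rules}, $\Lambda$ is a subring with $1$, and it is normalized by
every $\rho_c(f)$.

\begin{lemma}\label{topology}
{\rm (a)} The abelian group $\tr(\Lambda)$ is finitely generated.

{\rm (b)} If $T\in\Mod(\Sigma)$ is a Dehn twist, then $\rho_c(T)$ has finite
order and lies in the complex span of $\Lambda$.
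\end{lemma}

\begin{proof}
(a) Fix a surgery presentation of $\hS\times S^1$, with $m$ components, say.
By (Z2) and \eqref{Z}, for every $L$ we have
\[
\tr\Phi_c(L)\doteq Z(\hS\times S^1,K_c\cup L)\in\cD^{-m-1}\cO .
\]
So $\tr(\Lambda)$ is contained in the finitely generated group
$\cD^{-m-1}\cO$.

(b) Let $T$ be the twist along a curve $\gamma\subset\Sigma$. For $k\in\Z$,
let $H^k\subset\Sigma\times(0,1)$ be the link consisting of
$\gamma\times\{\frac12\}$ with the surface framing and a small meridian of it
with framing $k$. By the slam--dunk move \cite[Section 5.3]{GS}, surgery on
$H^k$ is $(-1/k)$--surgery on $\gamma\times\{\frac12\}$; for $k=0$ it changes
nothing. By Lickorish's description of twists \cite{Li}, this surgery turns
$C_{\id}$ into $C_{T^{\varepsilon k}}$, where $\varepsilon=\pm1$ depends only
on the handedness of $T$. Hence (Z3) gives
\[
\rho_c(T^{\varepsilon k})\doteq
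\cD^{-2}\sum_{i,j\in I}d_i\,d_j\,\theta_j^{\,k}\;\Phi_c(H^0_{i,j}),
\]
where $i$ is the color of $\gamma$ and $j$ is that of the meridian. Taking
$k=\varepsilon$, we see that $\rho_c(T)$ is in the span of $\Lambda$. The
right hand side is the same for $k=\varepsilon r$ and for $k=0$, so
$\rho_c(T)^r\doteq\id$. Since $\kappa$ is a root of unity, $\rho_c(T)$ has
finite order.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Write $f=T_1\cdots T_l$ as a product of right-- and left--handed Dehn twists
\cite[Chapter 4]{FM}. Then $\rho_c(f)\doteq t$, where
$t=\rho_c(T_1)\cdots\rho_c(T_l)$. By Lemma \ref{topology}, we can apply
Lemma \ref{algebra} to $t$ and $x=\Phi_c(L)$.
\end{proof}

\section{Applications}

\subsection{Proof of Theorem \ref{general}}
Let $I$ index the simple objects of $\cC$, with dimensions $d_i$ and twists
$\theta_i$. Formulas \eqref{Z} and \eqref{surgery} and properties (Z1)--(Z3)
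hold for $\cC$ \cite{Tur}, and the invariant in the theorem is $\cD Z(M,L)$.
The $\theta_i$ and $\kappa$ are roots of unity by the theorem of
Anderson--Moore and Vafa \cite[Theorem 3.1.19]{BK}. The $d_i$ are invariants
of the unknot, so they and $\cD$ are algebraic integers.

Let $r$ be a common multiple of the orders of the $\theta_i$. Let $\cO$ be the
ring of integers of a number field containing $\cD$, $\kappa$ and all link
invariants. With this notation, the proof in Section \ref{integrality} that
$\cD Z(M,L)$ is an algebraic integer applies word for word. \qed

\subsection{Quantum groups}
Let $\mathfrak g$ be a simple Lie algebra, and consider the semisimple
quotient of the category of tilting modules of $U_q(\mathfrak g)$ at a root of
unity. Its simple objects are Weyl modules. The corresponding link invariants
are values of Laurent polynomials with integer coefficients in a fixed
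fractional power of $q$ \cite{Le1}. So Theorem \ref{general} gives the
following.

\begin{corollary}
If $\cC$ is such a quotient, or a ribbon subcategory of one, and $\cC$ is
modular, then the WRT invariants associated with $\cC$, normalized to be $1$ on
$S^3$, are algebraic integers.
\end{corollary}

For $\mathfrak g=sl_2$ this is contained in \cite{BCL}. In higher rank, the
earlier results known to us assume that the root of unity has prime order
\cite{MW,TY,Le2} or that $M$ is an integral homology sphere \cite{HL}.

\end{document}
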